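\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\tR}{\tilde{R}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CC}{\textsf{CONGESTED-CLIQUE}}
\newcommand{\Lower}{\textsc{Lower}}
\newcommand{\Solve}{\textsc{Solve}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}:}

\title{Deterministic Massively Parallel Computation Algorithms for\\ MIS, Matching, and Vertex Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give \emph{deterministic} $O(\log\log\Delta)$-round algorithms for maximal independent set (MIS), maximal matching, and $2$-approximate minimum vertex cover on $n$-vertex graphs of maximum degree $\Delta$. They run in the Massively Parallel Computation (MPC) model, with $\tO(n)$ memory per machine and linear total memory, and in the \CC{} model. They compare with earlier work as follows.
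\begin{itemize}
\item They remove all randomness from the $O(\log\log\Delta)$-round algorithms of Ghaffari, Gouleakis, Konrad, Mitrovi\'c, and Rubinfeld [PODC'18] for MIS and of Behnezhad, Hajiaghayi, and Harris [FOCS'19] for maximal matching.
\item They are exponentially faster than the best previous deterministic algorithms, which take $O(\log\Delta)$ rounds of \CC{} (Czumaj, Davies, and Parter [SPAA'20]).
\item In \CC{} they take $O(\log(2+\log\Delta/\sqrt{\log n}))$ rounds, which equals the best known randomized bound for every value of $\Delta$.
\end{itemize}
The matching and vertex cover algorithms use polynomial-time local computation. The MIS algorithm uses exhaustive local search, which both models permit.
\end{abstract}

\section{Introduction}

Maximal independent set (MIS), maximal matching, and vertex cover are standard benchmarks for models of parallel computation. The algorithms of Luby~\cite{Luby} and of Alon, Babai, and Itai~\cite{ABI} solve them in $O(\log n)$ randomized iterations. These algorithms need only pairwise independence, and they have long served as the model examples of derandomization.

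Much faster algorithms exist when a machine can hold about $n$ words. Ghaffari, Gouleakis, Konrad, Mitrovi\'c, and Rubinfeld~\cite{GGKMR} compute an MIS in $O(\log\log\Delta)$ rounds, and $(2+\eps)$-approximations of maximum matching and minimum vertex cover in $O(\log\log n)$ rounds. Their algorithms and the later ones rely on a large amount of randomness, and deterministic algorithms have remained at a logarithmic number of rounds. In this paper we close that gap.

\subsection{The Models}

The input is a graph with $n$ vertices, $m$ edges, and maximum degree $\Delta$. A word has $O(\log n)$ bits.

\subsubsection{The MPC model}
In the MPC model~\cite{KSV,GSZ}, the edges are initially spread over a set of machines. In each round every machine computes on its own data and then sends messages to other machines.

\paragraph{Space} The memory of a machine bounds what it sends and receives in a round and what it keeps between rounds. Our machines have $O(n)$ words, except for one machine that holds $\tO(n)$ words in the final step. The total memory is $O(n+m)$ words.

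\paragraph{Communication vs.\ computational complexity} The cost of an algorithm is its number of rounds, and the computation inside a round is unrestricted. Our matching algorithm does not need this freedom: it runs in polynomial time and within the stated memory. Our MIS algorithm does need it. It performs exhaustive searches, and we claim no polynomial bound on their time and no $\tO(n)$ bound on their scratch space.

\subsubsection{\CC}
In this model~\cite{LPPP} every vertex is a player that initially knows its incident edges. In a round, each pair of players can exchange one word. Local time and space are unrestricted.

\subsection{Related Work}

\paragraph{Randomized algorithms} For MIS, the bound $O(\log\log\Delta)$ is due to~\cite{GGKMR}; see also~\cite{Konrad}. For approximate matching, Czumaj et al.~\cite{CLMMOS} obtained $O((\log\log n)^2)$ rounds, and this was lowered to $O(\log\log n)$ in~\cite{GGKMR,ABBMS}. Behnezhad, Hajiaghayi, and Harris~\cite{BHH} find a maximal matching in $O(\log\log\Delta)$ rounds. Censor-Hillel, Even, Flin, and Halld\'orsson~\cite{CEFH} solve both maximal problems in $O(\log(2+\log\bar d/\sqrt{\log n}))$ rounds of \CC, where $\bar d\le\Delta$ is the average degree. No $o(\log\log n)$-round algorithm is known for general graphs. In the semi-streaming model, $\Theta(\log\log n)$ passes is optimal for MIS~\cite{AKNS}.

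\paragraph{Deterministic algorithms} Censor-Hillel, Parter, and Schwartzman~\cite{CPS} compute an MIS in $O(\log n\log\Delta)$ rounds of \CC. The work closest to ours is that of Czumaj, Davies, and Parter~\cite{CDP}. They solve MIS and maximal matching in $O(\log\Delta)$ rounds of \CC, and in $O(\log\Delta+\log\log n)$ MPC rounds with $O(n^\delta)$ memory per machine and $O(m+n^{1+\delta})$ in total, for any constant $\delta>0$. Fischer, Giliberti, and Grunau~\cite{FGG} replace $\Delta$ by the arboricity in the latter bound. To our knowledge, no deterministic $o(\log n)$-round algorithm was known for general graphs in our setting, even with unrestricted local computation. A generic non-uniform derandomization is available in MPC if the number of machines may be multiplied by a polynomial in $n$~\cite{CDP2}. Neither \CC{} nor MPC with linear total memory has room for that.

\subsection{Our Contributions}

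Our first result concerns MIS. Its main step is in Section~\ref{sec:mis}.

\begin{theorem}\label{thm:mis}
There is a deterministic algorithm that computes an MIS in $O(\log\log\Delta)$ MPC rounds, with $\tO(n)$ memory per machine and $O(n+m)$ words of total memory. In \CC, an MIS can be computed deterministically in $O(\log(2+\log\Delta/\sqrt{\log n}))$ rounds.
\end{theorem}

Our second result concerns matching and vertex cover. Its main step is in Section~\ref{sec:matching}.

\begin{theorem}\label{thm:matching}
There is a deterministic algorithm that computes a maximal matching, and hence $2$-approximations of maximum matching and minimum vertex cover, within the round and memory bounds of Theorem~\ref{thm:mis}. Its local computation takes polynomial time.
\end{theorem}

Fischer, Mitrovi\'c, and Uitto~\cite{FMU} reduce $(1+\eps)$-approximate matching deterministically to $\poly(1/\eps)$ steps of two kinds: finding an $O(1)$-approximate matching, and processing disjoint components of size $\poly(1/\eps)$. A step of the second kind takes $O(1)$ MPC rounds by sorting, so we obtain the following.

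\begin{corollary}
For every constant $\eps>0$, a $(1+\eps)$-approximate maximum matching can be computed deterministically in $\poly(1/\eps)\cdot\log\log n$ MPC rounds, with $\tO(n)$ memory per machine.
\end{corollary}

Two questions remain open. We do not obtain $o(\log\log n)$ rounds on general graphs, which is also open for randomized algorithms. We also do not know whether Theorem~\ref{thm:mis} holds with polynomial-time local computation. The constants in our bounds are very large, and we have not tried to optimize them.

\subsection{Our Techniques}

For both problems we show that $O(1)$ deterministic rounds reduce the number of edges from $n\Delta$ to $n\Delta^{1-c}$, for a constant $c>0$. One derandomized iteration of Luby's algorithm gains only a constant factor.

\paragraph{Maximal independent set} We would like to replace the random sample of~\cite{GGKMR} by a fixed \emph{pool} of vertices. The difficulty is that an independent set chosen inside the pool may dominate the pool and little else. We avoid this by analyzing a \emph{uniformly random independent set} of a sample instead of a greedy one. In such a set every vertex is unpredictable even when all the others are known. We show that the number of vertices dominated by any such random set is, in expectation, Lipschitz in the cut norm of the adjacency matrix. The graph can therefore be replaced by a matrix whose rows have short descriptions, and for that matrix the machines can choose a good pool separately. The rows of the pool are a polynomially small part of the input, and the memory saved pays for a counting argument that removes the remaining randomness.

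Several ingredients are classical. Uniformly random independent sets are used in this way in extremal combinatorics~\cite{Shearer,DJPR}, and our change of summation is a discrete form of the Georgii--Nguyen--Zessin formula~\cite{NZ}. The short descriptions come from a multiplicative-weights version~\cite{TTV,HR} of weak regularity~\cite{FK}. We also use merge-and-reduce for $\eps$-approximations~\cite{CM} and the counting argument of Adleman and Newman~\cite{Adleman,Newman}.

\paragraph{Matching and vertex cover} We use the vertex partitioning of~\cite{CLMMOS} and, as in~\cite{GGKMR}, compare the local computations with a centralized fractional matching. Ours nearly minimizes a convex potential of matrix-scaling type. Convexity makes it so stable that almost $3$-wise independence suffices. We first compute a cut sparsifier, which leaves enough memory to try all hash functions at once. The sparsifier splits the edges by pairs of vertex classes, as in~\cite{Korhonen}, and applies the trace method with almost independent bits, as in~\cite{BL}.

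\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation} For a graph $G=(V,E)$, let $A_G$ be its adjacency matrix, $e(G)$ its number of edges, and $e_G(U)$ the number of edges inside $U\subseteq V$. We write $\Gamma(v)$ for the \emph{closed} neighborhood of $v$, and $\Gamma(X)=\bigcup_{v\in X}\Gamma(v)$. The \emph{residual graph} of an independent set $I$ is $G-\Gamma(I)$. That of a matching is obtained by deleting the matched vertices. Logarithms are binary.

For a matrix $M$, let $\|M\|=\max f^{\top}Mg$, where $f$ and $g$ range over vectors with entries in $[-1,1]$. Writing $M(P\times Q)$ for the sum of the entries in $P\times Q$, we have $\|M\|\le4\max_{P,Q}|M(P\times Q)|$. If $M$ is $\nu\times\nu$, then $\|M\|\le\nu\|M\|_2$, where $\|\cdot\|_2$ is the spectral norm. For graphs $G,H$ on the same vertices,
\begin{equation}\label{eq:cut}
|e_G(U)-w\,e_H(U)|\le\tfrac12\|A_G-wA_H\|\qquad\text{for all }U.
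\end{equation}

\paragraph{Routing} With $O(n)$ words per machine, sorting, prefix sums, and broadcasting $O(n)$ words take $O(1)$ deterministic rounds~\cite{Goodrich,GSZ}. So in $O(1)$ rounds we can copy records and regroup them into tasks of $O(n)$ words, each placed on a single machine, provided the tasks together fit in the total memory. We use this without comment. By Lenzen's routing scheme~\cite{Lenzen}, $O(1)$ rounds of \CC{} deliver any set of messages in which each player sends and receives $O(n)$ words. Hence \CC{} simulates $O(n)$ such machines with constant overhead.

\paragraph{Relevant Concentration Bounds} Hoeffding's inequality says that a sum of at most $g$ independent mean-zero variables, each ranging over an interval of length $b$, exceeds $\tau$ in absolute value with probability at most $2\exp(-2\tau^2/(gb^2))$. The Chernoff bound says that a binomial variable $X$ satisfies $\Pr[X\ge x]\le2^{-x}$ for $x\ge6\,\E X$. A \emph{$q$-sample} of a set contains each element independently with probability $q$.

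\begin{lemma}\label{lem:conc}
Let $Y$ be a $q$-sample of a set of size at most $\sigma/q$. Suppose that $\Psi(Y)$ changes by at most $b$ when one element is added to $Y$. Then $\Pr[\Psi\ge\E\Psi+\tau]\le\exp(-\tau^2/(4\sigma b^2))$ for $0<\tau\le2\sigma b$.
\end{lemma}
\begin{proof}
Reveal the elements one at a time. Each martingale difference is at most $b$ in absolute value and has conditional variance at most $qb^2$. Since $e^x\le1+x+x^2$ on $[-1,1]$, we get $\E e^{\theta(\Psi-\E\Psi)}\le e^{\theta^2\sigma b^2}$ for $0<\theta\le1/b$. Apply Markov's inequality with $\theta=\tau/(2\sigma b^2)$.
\end{proof}

\paragraph{Standing assumptions} We assume that $n$ exceeds a large constant, since otherwise one machine solves the problem. Put $c=1/2000$ and $\Delta_0=(2\log n)^{1000}$. Until the end of Section~\ref{sec:matching}, $G=(V,E)$ is a graph on $N\le n$ vertices whose degrees are \emph{less than} an integer $\Delta$, where
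\[
\Delta_0\le\Delta\le N\qquad\text{and}\qquad e(G)>N\Delta^{1-c}.
\]
Let $K$ be the power of two with $K\le\Delta^{1/1000}<2K$. Then
\[
K\ge\log n,\qquad K^{1000}\le\Delta\le K^{2000},\qquad N\Delta/K\le e(G).
\]
In particular $K$ exceeds any fixed constant. A computation is \emph{fast} if it is deterministic and takes $O(1)$ rounds, with $O(n)$ words per machine and $O(n+e(G))$ words in total. By the last inequality, $O(N\Delta/K)$ words are always available.

\paragraph{Sparsification} Both algorithms use the following lemma.

\begin{lemma}[Sparsifier]\label{lem:sparse}
Let $G_0$ be a spanning subgraph of $G$. A fast computation with polynomial local time finds a subgraph $H$ of $G_0$ and a power $w$ of $K$ such that $K^{23}\le\Delta/w<K^{24}$, all degrees of $H$ are at most $2\Delta/w$, and $\|A_{G_0}-wA_H\|\le N\Delta/K$.
\end{lemma}
\begin{proof}
Let $d_i=\Delta/K^i$. As long as $d_i\ge K^{24}$, we construct $G_{i+1}\subseteq G_i$ with
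\begin{equation}\label{eq:step}
K^i\,\|A_{G_i}-KA_{G_{i+1}}\|\le24N\Delta/K^3 .
\end{equation}
There are at most $2000$ steps, so the accumulated error is always at most $N\Delta/K^2$. By~\eqref{eq:cut}, this gives $e(G_i)\le Nd_i$ at the start of each step.

\paragraph{Pieces} Let $t=\lceil\sqrt{d_i}\rceil$, so that $t\ge K^{12}$ and $t^2\le2d_i$. Split $V$ into $t$ classes of size at most $2N/t$. Group the edges by the pair of classes of their endpoints, and cut the groups into at most $2t^2$ pieces of at most $N$ edges. Each piece goes to a machine, which splits every vertex into as few copies of degree at most $t$ as possible. The resulting graph $P$ has $\nu\le4N/t+2N/t=6N/t$ vertices.

\paragraph{Thinning a piece} Let $P'$ be a $(1/K)$-sample of the edges of $P$. Put $M=KA_{P'}-A_P$ and $k=\lceil\log n/\log K\rceil$. A closed walk of length $2k$ contributes to $\E\tr M^{2k}$ only if it uses each of its edges at least twice. At most $k$ steps of such a walk reach a new vertex, so there are at most $\nu\,2^{2k}t^k(k+1)^{2k}$ such walks. Therefore
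\[
\E\tr M^{2k}\le\nu\,\big(2(k+1)K\sqrt t\,\big)^{2k}.
\]
The term of each walk depends on at most $2k\log K=O(\log n)$ random bits, and the terms have total absolute value at most $\nu(tK)^{2k}=n^{O(1)}$. There are explicit sample spaces of size $\poly(n)$ in which any $O(\log n)$ bits are within statistical distance $n^{-O(1)}$ of uniform, for any choice of the constants~\cite{NN,AGHP}. Over a suitable such space the expectation changes by at most $1$. Since $\nu+1\le K^{2k}$ and $2(k+1)\le K$, some point of the space has $\tr M^{2k}\le(K^3\sqrt t)^{2k}$. The machine finds it by trying all points, computing the traces by sparse matrix--vector products.

For this point $\|M\|_2\le K^3\sqrt t\le t/K^3$, and so $\|M\|\le6N/K^3$. Merging the copies of a vertex does not increase $\|\cdot\|$. Summing over the pieces gives~\eqref{eq:step}.

\paragraph{Degrees} Let $G_i$ be the last graph and $w=K^i$. We have $\sum_v|w\deg_{G_i}(v)-\deg_{G_0}(v)|\le N\Delta/K^2$. A vertex with $\deg_{G_i}(v)>2\Delta/w$ contributes at least $w\deg_{G_i}(v)/2$ to this sum. Deleting all edges at such vertices thus adds at most $4N\Delta/K^2$ to the error, and yields $H$.
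\end{proof}

\section{Maximal Independent Set}\label{sec:mis}

In this section we prove the following lemma. Section~\ref{sec:finish} derives Theorem~\ref{thm:mis} from it.

\begin{lemma}[Edge reduction for MIS]\label{lem:mis}
A fast computation finds an independent set whose residual graph has at most $N\Delta^{1-c}$ edges.
\end{lemma}

We write $R(X)=e(G-\Gamma(X))$ for $X\subseteq V$, and we fix the parameters
\[
p=K^{-30},\qquad q=\frac{K}{p\Delta},\qquad\lambda=5q,\qquad D=Kp\Delta=\frac{\Delta}{K^{29}},\qquad y=\frac{K^2N}{\Delta}.
\]

\subsection{Diffuse Sets and Representative Pools}

We do not ask the pool to predict the size of every neighborhood $\Gamma(X)$. We ask this only in expectation, and only for the following random sets.

\begin{definition}[Diffuse set]
A random set $Z\subseteq V$ is \emph{diffuse} if $\Pr[Z=X\cup\{u\}]\le\lambda\Pr[Z=X]$ for all $X\subseteq V$ and all $u\notin X$.
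\end{definition}

Summing over $X$ shows that $\Pr[u\in Z]\le\lambda$, and so $\E|Z|\le\lambda N$.

\begin{definition}[Representative pool]
A set $S\subseteq V$ is a \emph{representative pool} if $|S|\le2pN$ and every diffuse $Z$ satisfies
\[
\Big|\,\tfrac1p\,\E|\Gamma(Z)\cap S|-\E|\Gamma(Z)|\,\Big|\le N/K .
\]
A vertex $x\in V$ is \emph{heavy} if $|\Gamma(x)\cap S|>D$. We write $S'$ for the set of vertices of $S$ that are not heavy.
\end{definition}

The distribution of $Z$ in this definition may depend on $S$.

\subsection{Edge Reduction in $O(1)$ Rounds of MPC}

\begin{framed}
\noindent{\bf Deterministic edge reduction for MIS}
\begin{enumerate}
\item[(1)] Find a representative pool $S$, and broadcast $S$ and $S'$ (Lemma~\ref{lem:pool}).
\item[(2)] Compute and broadcast an $O(N)$-word function $\tR$ that approximates $R$ on small subsets of $S$ (Lemma~\ref{lem:est}).
\item[(3)] Every machine derives from $S'$ the same sets $Y_1,\dots,Y_r\subseteq S'$ (Lemma~\ref{lem:trials}). Deliver each graph $G[Y_j]$ to some machine.
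\item[(4)] Among all independent sets contained in some $Y_j$, output one that minimizes $\tR$.
\end{enumerate}
\end{framed}

\subsection{Analysis}

\paragraph{Roadmap} Section~\ref{sec:pool} constructs the pool. Section~\ref{sec:sample} shows that a random subset of $S'$ contains a good independent set. Section~\ref{sec:est} constructs $\tR$, and Section~\ref{sec:trials} replaces the random subset by a fixed family.

\subsubsection{Finding a representative pool}\label{sec:pool}

Let $A$ be $A_G$ plus the identity matrix. For $M\in[0,1]^{V\times V}$ and $X\subseteq V$, define
\[
f^M_X(x)=\prod_{u\in X}\big(1-M(x,u)\big).
\]
Thus $f_X^A$ is the indicator of $V\setminus\Gamma(X)$. The next lemma is the reason for considering diffuse sets.

\begin{lemma}[Interpolation]\label{lem:interp}
Let $W\in[0,1]^{V\times V}$, let $\xi\colon V\to[-1/p,1/p]$, and let $Z$ be diffuse. Then
\[
\Big|\,\E\sum_x\xi(x)\big(f^A_Z(x)-f^W_Z(x)\big)\Big|\le\frac\lambda p\,\|A-W\| .
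\]
\end{lemma}
\begin{proof}
For $\theta\in[0,1]$ let $M_\theta=(1-\theta)A+\theta W$ and $\phi(\theta)=\E\sum_x\xi(x)f_Z^{M_\theta}(x)$. Differentiating the products, and writing $X$ for $Z\setminus\{u\}$, gives
\[
\phi'(\theta)=\sum_{X\subseteq V}\ \sum_{x\in V}\sum_{u\notin X}\ \xi(x)f_X^{M_\theta}(x)\cdot(A-W)(x,u)\cdot\Pr[Z=X\cup\{u\}].
\]
For fixed $X$, the inner double sum is a bilinear form in $A-W$. Its left vector is bounded by $1/p$ and its right vector by $\lambda\Pr[Z=X]$. Hence $|\phi'(\theta)|\le(\lambda/p)\|A-W\|$.
\end{proof}

\begin{lemma}\label{lem:pool}
A fast computation finds a representative pool.
\end{lemma}
\begin{proof}
Put $t=\lceil\sqrt\Delta\rceil$, $\eta=p^2/K^3=K^{-63}$, and $\ell=K^2/\eta^2=K^{128}$.

\paragraph{Rectangles} Split the rows of $A$ into at most $t$ \emph{strips} of at most $2N/t$ rows. A strip contains at most $2N\Delta/t\le2Nt$ ones, and at most $N$ of them lie in any one column. Using prefix sums, cut each strip by columns into at most $3t$ \emph{rectangles} with at most $2N$ ones each. There are at most $3t^2\le6\Delta$ rectangles. Each is sent to a machine.

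\paragraph{Approximating a rectangle} Start with $W=1/N$ on all entries of the rectangle. Suppose there are a row set $P$ and a column set $Q$ with $|(A-W)(P\times Q)|>\eta N$. Let $\sigma=\pm\eta/4$ have the sign of $(A-W)(P\times Q)$. Multiply the entries of $W$ in $P\times Q$ by $1+\sigma$, and lower to $1$ any entry that exceeds $1$. Repeat while such $P,Q$ exist.

To bound the number of updates, consider the following potential, with both sums taken over the rectangle:
\[
\Phi=\sum_{(x,u):\,A(x,u)=1}\ln\frac1{W(x,u)}+\sum_{(x,u)}W(x,u).
\]
It is nonnegative, and initially at most $2N\ln N+N$. Since $\ln(1+\sigma)\ge\sigma-\sigma^2$, a multiplication changes it by at most
\[
-\sigma\,(A-W)(P\times Q)+\sigma^2A(P\times Q)\le-\eta^2N/4+\eta^2N/8 .
\]
Lowering an entry to $1$ does not increase $\Phi$, because $w$ and $w-\ln w$ are increasing for $w\ge1$. So the process stops after at most $8(2\ln N+1)/\eta^2\le\ell$ updates. The rectangles together define $W\in[0,1]^{V\times V}$ with
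\begin{equation}\label{eq:W}
\|A-W\|\le6\Delta\cdot4\eta N=24\eta N\Delta .
\end{equation}

\paragraph{Labels} The \emph{label} of a row $x$ records, for each rectangle of its strip and each update there, the sign of $\sigma$ and whether $x\in P$. It has $O(t\ell)$ words, and all labels together have $O(Nt\ell)\le O(N\Delta/K)$ words. The \emph{type} of a column $u$ in a strip consists of the index of its rectangle and the $\ell$ bits saying for which updates $u\in Q$. There are at most $3t2^\ell$ possible types, and we never need to communicate them. The entry $W(x,u)$ is a fixed function of the label of $x$ and the type of $u$. So a label assigns a value in $[0,1]$ to \emph{every} possible type. For a list $L$ of types, let $f_L(x)$ be the product, over the members of $L$, of one minus the value assigned by the label of $x$.

\paragraph{Choosing the pool} Let $g=\lfloor N/(t\ell)\rfloor$ and $z=\lceil K^2\lambda N\rceil$. Split the strips into groups of at most $g$ rows. There are at most $N/g+t\le2N/g$ groups. The labels of a group $B$ take $O(N)$ words and go to one machine. Write $\xi(x)=\one[x\in S]/p-1$. The machine chooses $S\cap B$ so that
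\begin{equation}\label{eq:net}
\Big|\sum_{x\in B}\xi(x)f_L(x)\Big|\le g/K^2\qquad\text{for every list $L$ of at most $z$ types.}
\end{equation}
Such a choice exists. The number of lists is at most $e^{\ell z}\le\exp(6K^{161}N/\Delta)$. By Hoeffding's inequality, a $p$-sample of $B$ violates~\eqref{eq:net} for a given list with probability at most $2\exp(-2gp^2/K^4)$. Finally $g\ge N/(4\sqrt\Delta\,\ell)$, so
\[
2gp^2/K^4\ge\frac{N}{2\sqrt\Delta\,K^{192}}\ge\frac{K^{308}N}{2\Delta},
\]
and a union bound applies.

\paragraph{The pool is representative} Summing~\eqref{eq:net} over the groups gives $|\sum_x\xi(x)f_X^W(x)|\le2N/K^2$ whenever $|X|\le z$. For $X=\emptyset$ this says $|\sum_x\xi(x)|\le2N/K^2$. It follows that $|S|\le2pN$ and $\sum_x|\xi(x)|\le3N$.

Let $Z$ be diffuse. Markov's inequality gives $\Pr[|Z|>z]\le1/K^2$, and so $|\E\sum_x\xi(x)f_Z^W(x)|\le5N/K^2$. By Lemma~\ref{lem:interp} and~\eqref{eq:W}, replacing $W$ by $A$ changes this expectation by at most $24\lambda\eta N\Delta/p=120N/K^2$. Therefore
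\[
\Big|\,\tfrac1p\,\E|\Gamma(Z)\cap S|-\E|\Gamma(Z)|\,\Big|=\Big|\,\E\sum_x\xi(x)\big(1-f_Z^A(x)\big)\Big|\le\frac{127N}{K^2}\le\frac NK.\qedhere
\]
\end{proof}

\subsubsection{A good independent set inside a sample}\label{sec:sample}

From now on, $S$ is a representative pool.

\begin{lemma}\label{lem:heavy}
At most $2N/K$ vertices are heavy, and $|S\setminus S'|\le6pN/K$.
\end{lemma}
\begin{proof}
The first claim follows from $\sum_x|\Gamma(x)\cap S|\le|S|\Delta\le2ND/K$. For the second, let $Z$ be a $(1/D)$-sample of $S$. It is diffuse because $1/(D-1)\le\lambda$. Also $\E|\Gamma(Z)|\le|S|\Delta/D\le2N/K$, and hence $\E|\Gamma(Z)\cap S|\le3pN/K$. Every heavy vertex lies in $\Gamma(Z)$ with probability at least $1/2$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:uniform}
Let $Y$ be a $q$-sample of $S'$, and let $I$ be uniformly random among all independent sets of $G[Y]$. Then $\E R(I)\le10N\Delta/K$.
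\end{lemma}
\begin{proof}
Write $U(X)=V\setminus\Gamma(X)$ and $U=U(I)$.

\paragraph{Adding one vertex} Let $X\subseteq S'$ be independent and let $u\in S'\cap U(X)$. We claim that
\begin{equation}\label{eq:ratio}
\tfrac q2\Pr[I=X]\le\Pr[I=X\cup\{u\}]\le q\Pr[I=X].
\end{equation}
Condition on $Y\setminus\{u\}=Y_0$. If $X\not\subseteq Y_0$, both probabilities vanish. Otherwise let $i_0$ and $i_1$ be the numbers of independent sets in $G[Y_0]$ and $G[Y_0\cup\{u\}]$, so that $i_0\le i_1\le2i_0$. The conditional probability of $I=X\cup\{u\}$ is $q/i_1$, and that of $I=X$ is $q/i_1+(1-q)/i_0$. Their ratio lies in $[q/2,q]$, which proves~\eqref{eq:ratio}. For all other pairs $X$ and $u\notin X$, we have $\Pr[I=X\cup\{u\}]=0$. In particular $I$ is diffuse.

\paragraph{Few edges survive at the pool} For every $v\in V$, the lower bound in~\eqref{eq:ratio} gives
\[
1\ge\Pr\big[|\Gamma(v)\cap I|=1\big]=\sum_{X:\,v\in U(X)}\ \sum_{u\in\Gamma(v)}\Pr[I=X\cup\{u\}]\ge\frac q2\,\E\big[\one[v\in U]\cdot|\Gamma(v)\cap U\cap S'|\big].
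\]
Define $\rho(x)=\E\big[\one[x\in U]\cdot|\Gamma(x)\cap U|\big]/\Delta$, which lies in $[0,1]$. Summing the last display over $v$, and using the symmetry of $\Gamma$, we get $\sum_{x\in S'}\rho(x)\le2N/(q\Delta)=2pN/K$. Together with Lemma~\ref{lem:heavy},
\begin{equation}\label{eq:pooldeg}
\sum_{x\in S}\rho(x)\le8pN/K .
\end{equation}

\paragraph{A second diffuse set} To pass from $S$ to $V$, let $J$ be a $(1/\Delta)$-sample of $U$, and let $Z=I\cup J$. We show that $Z$ is diffuse. An outcome $(I_0,J_0)$ has probability
\[
\Pr[I=I_0]\cdot\Delta^{-|J_0|}(1-1/\Delta)^{|U(I_0)|-|J_0|}.
\]
Consider the outcomes with $I_0\cup J_0=X\cup\{u\}$, where $u\notin X$. If $u\in J_0$, the outcome is $1/(\Delta-1)\le q$ times as likely as $(I_0,J_0\setminus\{u\})$. If $u\in I_0$, then deleting $u$ adds at most $\Delta$ vertices to $U(I_0)$. So the outcome is at most $q(1-1/\Delta)^{-\Delta}\le4q$ times as likely as $(I_0\setminus\{u\},J_0)$. Each of these two maps is injective and produces outcomes with union $X$. Hence $\Pr[Z=X\cup\{u\}]\le5q\Pr[Z=X]$.

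\paragraph{Combining the bounds} Let $\gamma(x)=\Pr[x\in\Gamma(Z)\setminus\Gamma(I)]$. Given $I$ with $x\in U$ and $|\Gamma(x)\cap U|=k\le\Delta$, this event has probability $1-(1-1/\Delta)^k\in[k/(2\Delta),k/\Delta]$. Thus $\rho(x)/2\le\gamma(x)\le\rho(x)$. Apply the defining property of $S$ to both $Z$ and $I$, and subtract. With~\eqref{eq:pooldeg} this gives
\[
\frac{\E R(I)}{\Delta}\le\frac12\sum_{x\in V}\rho(x)\le\sum_{x\in V}\gamma(x)\le\frac1p\sum_{x\in S}\gamma(x)+\frac{2N}K\le\frac{10N}K.\qedhere
\]
\end{proof}

Call $Y\subseteq S'$ \emph{good for $G$} if it contains an independent set $X$ with $R(X)\le11N\Delta/K$.

\begin{lemma}\label{lem:good}
A $q$-sample of $S'$ fails to be good for $G$ with probability at most $\exp(-N/(8K^3\Delta))$.
\end{lemma}
\begin{proof}
Let $\Psi(Y)$ be the minimum of $R(X)$ over the independent sets $X\subseteq Y$. Lemma~\ref{lem:uniform} gives $\E\Psi\le10N\Delta/K$. Removing one vertex from $X$ increases $R(X)$ by at most $\Delta^2$, so adding one vertex to $Y$ changes $\Psi$ by at most $\Delta^2$. Apply Lemma~\ref{lem:conc} with $b=\Delta^2$, $\tau=N\Delta/K$, and $\sigma=2KN/\Delta\ge q|S'|$.
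\end{proof}

\subsubsection{Estimating the number of residual edges}\label{sec:est}

\begin{lemma}\label{lem:est}
A fast computation finds a function $\tR$, described by $O(N)$ words, such that $|\tR(X)-R(X)|\le3N\Delta/K$ for every $X\subseteq S$ with $|X|\le y$.
\end{lemma}
\begin{proof}
Delete the edges that have a heavy endpoint. By Lemma~\ref{lem:heavy} there are at most $2N\Delta/K$ of them. Apply Lemma~\ref{lem:sparse} to what remains, obtaining $H$ and $w$. Replace each edge $uv$ of $H$ by the \emph{test} $(\Gamma(u)\cup\Gamma(v))\cap S$, with neighborhoods taken in $G$. The edge survives in $G-\Gamma(X)$ exactly when $X$ is disjoint from its test. By~\eqref{eq:cut}, $w$ times the number of tests disjoint from $X$ is within $2.5N\Delta/K$ of $R(X)$. There are at most $N\Delta/w\le NK^{24}$ tests, each of size at most $2D$, so they take $O(N\Delta/K^5)$ words.

We now shrink the list of tests. Let $g=\lceil N/D\rceil\ge K^{29}N/\Delta$. While there are $M>g$ tests, split them into at most $2M/g$ groups of at most $g$ tests. A group takes $O(N)$ words and goes to one machine. The machine keeps a sublist such that, for every $X\subseteq S$ with $|X|\le y$,
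\[
\big|K\cdot\#\{\text{kept tests disjoint from }X\}-\#\{\text{tests of the group disjoint from }X\}\big|\le g/K^2 .
\]
A $(1/K)$-sample fails for a given $X$ with probability at most $2\exp(-2g/K^6)\le2\exp(-2K^{23}N/\Delta)$. There are at most $\exp(K^3N/\Delta)$ sets $X$, so such a sublist exists. We then multiply $w$ by $K$.

An iteration changes the estimate by at most $2wM/K^2$, where $w$ and $M$ are the values before it. Taking $X=\emptyset$ shows that $M$ drops by a factor of at least $K/2$, and that $wM$ grows by a factor of at most $1+2/K^2$. Initially $M/g\le\Delta$ and $wM\le N\Delta$. So there are $O(1)$ iterations, and they add a total error of $O(N\Delta/K^2)$. The final list and the final $w$ define $\tR$.
\end{proof}

\subsubsection{Removing the remaining randomness}\label{sec:trials}

The \emph{summary} of an execution is the pair $(G[S'],\tR)$ obtained after step~(2). Since $S'$ has no heavy vertex, $e(G[S'])\le|S|D\le2Kp^2N\Delta$. This bound exceeds $N$, so a summary has $O(Kp^2N\Delta\log n)$ bits. Thus, for fixed $n,V,\Delta,S'$, at most $\exp(K^3p^2N\Delta)$ summaries can occur over all input graphs.

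\begin{lemma}\label{lem:trials}
Let $r=\lceil K^7p^2\Delta^2\rceil$. There are sets $Y_1,\dots,Y_r\subseteq S'$, depending only on $n,V,\Delta,S'$, with the following properties.
\begin{enumerate}
\item[(A)] Each $Y_j$ has at most $y$ vertices, and each pair of vertices lies in at most $12K^9$ of the sets.
\item[(B)] For every summary $(G[S'],\tR)$ that can occur, some $Y_j$ contains an independent set $X$ of $G[S']$ with $\tR(X)\le14N\Delta/K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let the $Y_j$ be independent $q$-samples of $S'$. We have $\E|Y_j|\le2KN/\Delta\le y/6$ and $y\ge K^2$. A pair lies in $rq^2\le2K^9$ sets in expectation. Since $K\ge\log n$ and $r\le n^2$, the Chernoff bound and a union bound show that (A) fails with probability $o(1)$.

For each summary that can occur, fix one graph $G^*$ that produces it. By Lemma~\ref{lem:good}, the probability that no $Y_j$ is good for $G^*$ is at most
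\[
\exp\big(-rN/(8K^3\Delta)\big)\le\exp\big(-K^4p^2N\Delta/8\big).
\]
By a union bound over the summaries, some choice of the sets satisfies (A) and includes a good set for every $G^*$. Let $X\subseteq Y_j$ witness that $Y_j$ is good for $G^*$. Then $X$ is independent in $G^*[S']=G[S']$. Lemma~\ref{lem:est}, applied to $G^*$, gives $\tR(X)\le(11+3)N\Delta/K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mis}]
Steps (1) and (2) are fast by Lemmas~\ref{lem:pool} and~\ref{lem:est}. In step (3), every machine takes the lexicographically first family that satisfies Lemma~\ref{lem:trials}, which requires no communication. Each $G[Y_j]$ has at most $yD\le N$ edges. By (A), these graphs together have at most $12K^9\cdot2Kp^2N\Delta\le N\Delta/K$ edges, and also $r\le N\Delta/K$. So step (3) is fast. In step (4), each machine finds its best candidate, and the best of these is broadcast.

By (B), the output $X$ has $\tR(X)\le14N\Delta/K$. By Lemma~\ref{lem:est}, $R(X)\le17N\Delta/K\le N\Delta^{1-c}$.
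\end{proof}

\section{Matching and Vertex Cover}\label{sec:matching}

We now prove the analogue of Lemma~\ref{lem:mis} for matchings.

\begin{lemma}[Edge reduction for matching]\label{lem:matching}
A fast computation with polynomial local time finds a matching whose residual graph has at most $N\Delta^{1-c}$ edges.
\end{lemma}

Apply Lemma~\ref{lem:sparse} to $G$ to get $H$ and $w$. The degrees of $H$ are at most $d=2\Delta/w$, and $2K^{23}\le d<2K^{24}$. In this section we set
\[
\delta=K^{-2},\qquad\mu=K^3/d,\qquad t=K^{13}.
\]

\subsection{A Centralized Fractional Matching}

For a subgraph $F$ of $H$, a number $\beta>0$, and a positive vector $a$ indexed by the vertices, define the \emph{load}
\[
L_v^{F,\beta}(a)=a_v\Big(1+\beta\sum_{u:\,uv\in F}a_u\Big).
\]
We call $a$ \emph{balanced for $(F,\beta)$} if $K^{-17}\le a_v\le1$ and $|L_v^{F,\beta}(a)-1|\le\delta$ for all $v$. One should think of $\beta a_ua_v$ as the weight of the edge $uv$, and of $a_v$ as the unused capacity of $v$.

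\begin{lemma}\label{lem:balanced}
If $\beta d\le K^{16}$, a balanced vector for $(F,\beta)$ exists and can be found in polynomial time.
\end{lemma}
\begin{proof}
Start with $a=\one$. While some load $L_v$ is below $1-\delta$ or above $1+\delta$, respectively multiply or divide $a_v$ by $1+\delta/2$. An entry grows only when it is below $1-\delta$, so all entries stay at most $1$. An entry shrinks only when it is above $1/(1+\beta d)$, so all entries stay above $K^{-17}$.

The potential $\sum_v(a_v-\ln a_v)+\beta\sum_{uv\in F}a_ua_v$ is nonnegative and initially $\poly(n)$. An update multiplies $a_v$ by $1+\sigma$, where $\delta/3\le|\sigma|\le\delta/2$ and $\sigma$ has the sign of $1-L_v$. This changes the potential by $\sigma L_v-\ln(1+\sigma)\le\sigma(L_v-1)+\sigma^2\le-\delta^2/6$. So there are $\poly(n)$ updates. Each $a_v$ is stored in one word, as an exponent of $1+\delta/2$.
\end{proof}

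\subsection{Simulation in $O(1)$ Rounds of MPC}

We use a standard family $\mathcal H$ of hash functions $V\to[t]$. Read the bits of a vertex identifier as the coefficients of a polynomial of degree less than $K$ over the field with $K^{40}$ elements. Evaluate it at a random point, apply a random polynomial of degree at most $2$ to the result, and keep $\log t$ bits. Three given vertices collide in the first step with probability at most $3K/K^{40}$. So their hash values are within statistical distance $K^{-38}$ of being independent and uniform. The family has $K^{160}$ members.

\begin{framed}
\noindent{\bf Deterministic edge reduction for matching}
\begin{enumerate}
\item[(1)] For every $h\in\mathcal H$ in parallel:
\begin{enumerate}
\item[(a)] Partition $V$ into $t$ parts according to $h$. Let $F$ consist of the edges of $H$ inside the parts.
\item[(b)] Send each part that has at most $N$ edges of $F$ to a machine, and skip the other parts.
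\item[(c)] On each part, compute a vector $b$ that is balanced for $(F,\mu t)$. Then find a matching of the part that covers as many vertices with $b_v\le2/K$ as possible.
\item[(d)] Let $M_h$ be the union of these matchings.
\end{enumerate}
\item[(2)] Output a matching $M_h$ whose residual graph in $H$ has the fewest edges.
\end{enumerate}
\end{framed}

Lemma~\ref{lem:balanced} applies in (c) because $\mu td=K^{16}$, and the matching in (c) is a maximum-weight matching with weights in $\{0,1,2\}$. The total memory is $O(K^{160}Nd)\le O(N\Delta/K)$. So the algorithm is fast and has polynomial local time.

\subsection{Analysis}

Fix a vector $a$ that is balanced for $(H,\mu)$. It is used only in the analysis and does not depend on $h$. Let $C=\{v:a_v\le1/K\}$. Choose $h\in\mathcal H$ uniformly at random, and extend $b$ to the skipped parts by Lemma~\ref{lem:balanced}. Let $C_h=\{v:b_v\le2/K\}$.

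\begin{lemma}[Stability]\label{lem:stable}
$\E|C\setminus C_h|=O(N\log K/K)$.
\end{lemma}
\begin{proof}
Write $L_v$ for $L_v^{F,\mu t}$. We have
\[
L_v(a)-L_v^{H,\mu}(a)=\mu a_v\sum_{u:\,uv\in H}a_u\big(t\,\one[h(u)=h(v)]-1\big).
\]
If $h$ were exactly $3$-wise independent, the summands would have mean zero and be uncorrelated. The second moment would then be at most $\mu^2dt\le K^{-4}/2$. Using $\mathcal H$ adds at most $2K^{-38}(\mu dt)^2=2K^{-6}$, so the expected absolute value is at most $K^{-2}$. Both $L_v^{H,\mu}(a)$ and $L_v(b)$ are within $\delta$ of $1$. Hence $\E|L_v(a)-L_v(b)|\le3/K^2$.

Next, regrouping the terms by edges gives
\[
\sum_v\big(L_v(a)-L_v(b)\big)\ln\frac{a_v}{b_v}=\sum_v(a_v-b_v)\ln\frac{a_v}{b_v}+\mu t\sum_{uv\in F}(a_ua_v-b_ub_v)\ln\frac{a_ua_v}{b_ub_v}.
\]
Every term on the right is nonnegative, and each $v\in C\setminus C_h$ contributes at least $(\ln2)/K$. Since $|\ln(a_v/b_v)|\le17\ln K$, the left side has expectation at most $51N\ln K/K^2$.
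\end{proof}

\begin{lemma}[Rounding]\label{lem:round}
In each part that is not skipped, $M_h$ covers at least a $1-4/K$ fraction of the vertices of $C_h$.
\end{lemma}
\begin{proof}
Give each edge $uv$ of the part the weight $x_{uv}=\mu tb_ub_v/(1+\delta)\le K^{-7}$. The total weight at $v$ is $(L_v(b)-b_v)/(1+\delta)$. This is at most $1$, and it is at least $1-3/K$ if $v\in C_h$.

By Edmonds' theorem~\cite{Edmonds}, a fractional matching is a convex combination of matchings if every vertex set $Q$ of odd size spans weight at most $(|Q|-1)/2$. The vector $(1-1/K)x$ satisfies this condition. If $|Q|\ge K$, the weight is at most $(1-1/K)|Q|/2$. If $|Q|<K$, it is at most $K^{-7}|Q|(|Q|-1)/2$. So some matching covers at least a $(1-1/K)(1-3/K)$ fraction of $C_h$ in the part, and step (c) does at least as well.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:matching}]
The expected number of edges in the part of a given vertex is at most
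\[
d\,(t^{-1}+K^{-38})+\tfrac12Nd\,(t^{-2}+K^{-38})\le2N/K^2 .
\]
By Markov's inequality, at most $2N/K^2$ vertices lie in skipped parts, in expectation. With Lemmas~\ref{lem:stable} and~\ref{lem:round}, the expected number of unmatched vertices of $C$ is $O(N\log K/K)$. Each of them has at most $d$ edges in $H$.

Every edge $uv$ of $H$ with no endpoint in $C$ has $\mu a_ua_v\ge\mu/K^2$, and $\sum_{uv\in H}\mu a_ua_v\le N$ because $a$ is balanced. So there are at most $NK^2/\mu=Nd/K$ such edges. Altogether, the best $M_h$ leaves $O(Nd\log K/K)$ edges of $H$. By~\eqref{eq:cut} and $wd=2\Delta$, it leaves $O(N\Delta\log K/K)\le N\Delta^{1-c}$ edges of $G$.
\end{proof}

\section{From Edge Reduction to Maximal Solutions}\label{sec:finish}

We now drop the standing assumptions on $G$ and treat the two problems together. We maintain an independent set or a matching of the input graph $G$. A vertex is \emph{present} if it lies in the residual graph, and all machines know which vertices are present. For a set $B$ of present vertices, let $\Delta(B)$ be one plus the maximum degree of $G[B]$. Note that $\Delta(B)\le|B|$.

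The procedure $\Solve(B)$ extends the solution by an MIS or a maximal matching of $G[B]$. The procedure $\Lower(B)$ extends it so that the degrees inside $B$ drop.

\begin{framed}
\noindent$\Lower(B)$, where $\Delta=\Delta(B)\ge\Delta_0$ and $\Delta'=\lceil\Delta^{1-c/2}\rceil$:
\begin{enumerate}
\item[(1)] If $G[B]$ has more than $|B|\Delta^{1-c}$ edges, apply Lemma~\ref{lem:mis} or Lemma~\ref{lem:matching} to $G[B]$.
\item[(2)] Let $B^+$ be the present vertices of $B$ with at least $\Delta'$ present neighbors in $B$. Run $\Solve(B^+)$.
\item[(3)] (Matching only.) Let $X$ be the vertices of $B^+$ that are still present and still have at least $\Delta'$ present neighbors in $B$. Match all of them inside $B$, by Lemma~\ref{lem:saturate}.
\end{enumerate}
\noindent$\Solve(B)$:
\begin{enumerate}
\item[(1)] If $|B|\cdot\Delta(B)\le n$, solve $G[B]$ greedily on one machine.
\item[(2)] Otherwise run $\Lower(B)$, and then run $\Solve$ on the vertices of $B$ that are still present.
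\end{enumerate}
\end{framed}

Counting edges after step (1) of $\Lower$ gives
\begin{equation}\label{eq:shrink}
|B^+|\le2|B|\Delta^{-c/2}\le|B|\Delta^{-c/3},\qquad\text{and also}\qquad\Delta'\le\Delta^{1-c/3}.
\end{equation}
For MIS, step (2) removes all of $B^+$. For matching, it leaves no edge between present vertices of $B^+$. The present neighbors of $X$ in $B$ then lie outside $B^+$, so they have fewer than $\Delta'$ present neighbors in $B$. The next lemma therefore applies in step (3). In both cases, all degrees among the present vertices of $B$ end up below $\Delta'$.

\begin{lemma}\label{lem:saturate}
Consider a bipartite subgraph of $G$ with sides $X$ and $X'$, where $|X|\le n\Delta^{-c/3}$ and $\Delta\ge\Delta_0$. Suppose the degrees are at least $\Delta'$ in $X$ and at most $\Delta'$ in $X'$. A matching that covers $X$ can be found deterministically in $O(1)$ rounds, with polynomial local time, $O(n)$ words per machine, and $O(n+m)$ words in total.
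\end{lemma}
\begin{proof}
Keep exactly $\Delta'$ edges at each vertex of $X$, and give them weight $1$. We shrink the support by canceling cycles, without changing the total weight at any vertex.

Suppose the support has $M$ edges. Split $X'$ into at most $M/n+1$ groups, each incident to at most $2n$ edges, and send each group to a machine. While its edges contain a cycle, the machine alternately raises and lowers the weights along the cycle until one of them is zero. It ends with a forest. The new support thus has at most $n+(M/n+1)|X|\le2n+M\Delta^{-c/3}$ edges. Initially $M\le n\Delta$, so $O(1)$ repetitions leave $O(n)$ edges, which we collect on one machine.

The weight is $\Delta'$ at every vertex of $X$ and at most $\Delta'$ at every vertex of $X'$. So the support satisfies Hall's condition, and the machine finds the matching.
\end{proof}

\begin{lemma}[Degree reduction]\label{lem:degree}
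If $\Delta=\Delta(B)\ge\Delta_1:=\Delta_0^{3/c}$, then $\Lower(B)$ takes $O(1)$ rounds, with $O(n)$ words per machine and $O(n+m)$ words in total.
\end{lemma}
\begin{proof}
Let $s=\Delta^{c/3}\ge\Delta_0$. By~\eqref{eq:shrink}, every call $\Solve(B')$ made during $\Lower(B)$ has $|B'|\le n/s$. If such a call does not stop in its first step, then $\Delta(B')>n/|B'|\ge s\ge\Delta_0$, so its call to $\Lower$ is legal. It makes two further calls to $\Solve$, one of them inside $\Lower$. By~\eqref{eq:shrink}, in both of them the product $|B'|\cdot\Delta(B')$ is smaller by a factor of at least $s^{c/3}$. This product starts at no more than $n\Delta=ns^{3/c}$, and the recursion stops once it is at most $n$. The depth is therefore $O(1/c^2)$. There are $O(1)$ calls in total, and each spends $O(1)$ rounds outside its recursive calls.
\end{proof}

It remains to finish graphs of small degree in \CC. The next lemma combines known ideas: the short seeds of~\cite{CDP}, and the neighborhood collection of~\cite{CZ,BCCDL}, which~\cite{CEFH} uses for the randomized version of the statement.

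\begin{lemma}\label{lem:low}
There is a constant $c'>0$ such that, on graphs with degrees below $\Delta_2=\lfloor2^{c'\sqrt{\log n}}\rfloor$, an MIS and a maximal matching can be computed deterministically in $O(1)$ rounds of \CC, with polynomial local time.
\end{lemma}
\begin{proof}
An iteration of Luby's algorithm removes a constant fraction of the edges in expectation, provided the choices of vertices within distance two are pairwise independent~\cite{Luby}. Linial's algorithm~\cite{Linial} colors the square of the graph with $O(\Delta_2^4)$ colors in $O(\log^*n)$ local rounds. Hashing these colors, an iteration needs only a shared seed of $O(\log\Delta_2)$ bits. Run $O(\log\Delta_2)$ iterations, on $G$ for MIS and on its line graph for matching. The expected number of residual edges of $G$ is then at most $n$. This process uses $O(\log^2\Delta_2)$ shared random bits, and the outcome at a vertex depends only on its $k$-hop neighborhood, where $k=O(\log\Delta_2)$. For small enough $c'$, all quantities of the form $2^{O(\log^2\Delta_2)}$ below are at most $\sqrt n$.

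To collect these neighborhoods, split the edges into $k\Delta_2$ classes of size $O(n/k)$, and split the vertices into $\Delta_2^{k+1}$ blocks of nearly equal size. Assign one player to each pair consisting of a $k$-tuple of classes and a block. There are $(k\Delta_2)^k\Delta_2^{k+1}\le\sqrt n$ such pairs. The player gathers the $O(n)$ edges of its classes. To each vertex $v$ of its block, it sends the at most $\Delta_2^{k+1}$ edges that lie on paths of length at most $k$ from $v$ within these classes. Every such path of $G$ is seen by some player, and every player sends and receives $O(n)$ words.

Each vertex now computes its residual degree under each of the at most $\sqrt n$ seeds, and sends the $j$th value to player $j$. The players select a seed that leaves at most $n$ edges. One player collects those edges and completes the solution.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:mis} and~\ref{thm:matching}]
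Let $B$ be the set of present vertices. By Lemma~\ref{lem:degree} and~\eqref{eq:shrink}, as long as $\Delta(B)\ge\Delta_1$, a call to $\Lower(B)$ takes $O(1)$ rounds and multiplies $\log\Delta(B)$ by at most $1-c/3$.

In MPC, $O(\log\log\Delta)$ calls bring $\Delta(B)$ below $\Delta_1=\poly(\log n)$. The residual graph then has at most $\min\{m,n\Delta_1\}$ edges, and one machine with $\tO(n)$ memory completes the solution greedily.

In \CC, we simulate the $O(1+m/n)=O(n)$ machines and stop as soon as $\Delta(B)\le\Delta_2$. Since $\Delta_2\ge\Delta_1$ for large $n$, this takes $O(\log(2+\log\Delta/\sqrt{\log n}))$ calls. Lemma~\ref{lem:low} then completes the solution.

All steps used for matching have polynomial local time. A maximal matching has at least half the maximum size, and its endpoints form a vertex cover of at most twice the minimum size.
\end{proof}

\paragraph{Remark} If the final MPC step is replaced by the algorithm of~\cite{CDP}, both problems are solved in $O(\log\log n)$ rounds with $O(n)$ words on every machine and $O(m+n^{1+\delta})$ words in total, for any constant $\delta>0$.

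\begin{thebibliography}{99}\small
\bibitem{Adleman} L.~Adleman. Two theorems on random polynomial time. FOCS 1978.
\bibitem{ABI} N.~Alon, L.~Babai, A.~Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. \emph{J. Algorithms}, 1986.
\bibitem{AGHP} N.~Alon, O.~Goldreich, J.~H{\aa}stad, R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Struct. Algorithms}, 1992.
\bibitem{ABBMS} S.~Assadi, M.~Bateni, A.~Bernstein, V.~Mirrokni, C.~Stein. Coresets meet EDCS: algorithms for matching and vertex cover on massive graphs. SODA 2019.
\bibitem{AKNS} S.~Assadi, C.~Konrad, K.~Naidu, J.~Sundaresan. $O(\log\log n)$ passes is optimal for semi-streaming maximal independent set. STOC 2024.
\bibitem{BHH} S.~Behnezhad, M.~Hajiaghayi, D.~G.~Harris. Exponentially faster massively parallel maximal matching. FOCS 2019.
\bibitem{BL} Y.~Bilu, N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica}, 2006.
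\bibitem{BCCDL} H.~D.~Bui, S.~Chandra, Y.-J.~Chang, M.~Dory, D.~Leitersdorf. Improved all-pairs approximate shortest paths in congested clique. PODC 2024.
\bibitem{CEFH} K.~Censor-Hillel, T.~Even, M.~Flin, M.~M.~Halld\'orsson. When MIS and maximal matching are easy in the Congested Clique. arXiv:2502.21031.
\bibitem{CPS} K.~Censor-Hillel, M.~Parter, G.~Schwartzman. Derandomizing local distributed algorithms under bandwidth restrictions. DISC 2017.
\bibitem{CM} B.~Chazelle, J.~Matou\v{s}ek. On linear-time deterministic algorithms for optimization problems in fixed dimension. \emph{J. Algorithms}, 1996.
\bibitem{CZ} S.~Chechik, T.~Zhang. Constant-round near-optimal spanners in congested clique. PODC 2022.
\bibitem{CDP} A.~Czumaj, P.~Davies, M.~Parter. Graph sparsification for derandomizing massively parallel computation with low space. SPAA 2020. arXiv:1912.05390.
\bibitem{CDP2} A.~Czumaj, P.~Davies, M.~Parter. Component stability in low-space massively parallel computation. PODC 2021.
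\bibitem{CLMMOS} A.~Czumaj, J.~{\L}\c{a}cki, A.~M\c{a}dry, S.~Mitrovi\'c, K.~Onak, P.~Sankowski. Round compression for parallel matching algorithms. STOC 2018.
\bibitem{DJPR} E.~Davies, M.~Jenssen, W.~Perkins, B.~Roberts. On the average size of independent sets in triangle-free graphs. \emph{Proc. AMS}, 2018.
\bibitem{Edmonds} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. \emph{J. Res. Nat. Bur. Standards B}, 1965.
\bibitem{FGG} M.~Fischer, J.~Giliberti, C.~Grunau. Deterministic massively parallel symmetry breaking for sparse graphs. SPAA 2023.
\bibitem{FMU} M.~Fischer, S.~Mitrovi\'c, J.~Uitto. Deterministic $(1+\eps)$-approximate maximum matching with $\poly(1/\eps)$ passes in the semi-streaming model and beyond. STOC 2022.
\bibitem{FK} A.~Frieze, R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica}, 1999.
\bibitem{GGKMR} M.~Ghaffari, T.~Gouleakis, C.~Konrad, S.~Mitrovi\'c, R.~Rubinfeld. Improved massively parallel computation algorithms for MIS, matching, and vertex cover. PODC 2018. arXiv:1802.08237.
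\bibitem{Goodrich} M.~T.~Goodrich. Communication-efficient parallel sorting. \emph{SIAM J. Comput.}, 1999.
\bibitem{GSZ} M.~T.~Goodrich, N.~Sitchinava, Q.~Zhang. Sorting, searching, and simulation in the MapReduce framework. ISAAC 2011.
\bibitem{HR} M.~Hardt, G.~N.~Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. FOCS 2010.
\bibitem{KSV} H.~Karloff, S.~Suri, S.~Vassilvitskii. A model of computation for MapReduce. SODA 2010.
\bibitem{Konrad} C.~Konrad. MIS in the Congested Clique model in $O(\log\log\Delta)$ rounds. arXiv:1802.07647.
\bibitem{Korhonen} J.~H.~Korhonen. Deterministic MST sparsification in the Congested Clique. arXiv:1605.02022.
\bibitem{Lenzen} C.~Lenzen. Optimal deterministic routing and sorting on the congested clique. PODC 2013.
\bibitem{Linial} N.~Linial. Locality in distributed graph algorithms. \emph{SIAM J. Comput.}, 1992.
\bibitem{LPPP} Z.~Lotker, E.~Pavlov, B.~Patt-Shamir, D.~Peleg. MST construction in $O(\log\log n)$ communication rounds. SPAA 2003.
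\bibitem{Luby} M.~Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM J. Comput.}, 1986.
\bibitem{NN} J.~Naor, M.~Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.}, 1993.
\bibitem{Newman} I.~Newman. Private vs.\ common random bits in communication complexity. \emph{Inf. Process. Lett.}, 1991.
\bibitem{NZ} X.~X.~Nguyen, H.~Zessin. Integral and differential characterizations of the Gibbs process. \emph{Math. Nachr.}, 1979.
\bibitem{Shearer} J.~B.~Shearer. On the independence number of sparse graphs. \emph{Random Struct. Algorithms}, 1995.
\bibitem{TTV} L.~Trevisan, M.~Tulsiani, S.~Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. CCC 2009.
\end{thebibliography}

\end{document}
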